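# The sharp threshold exponent for fast axisymmetrization of the Lamb–Oseen vortex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gallay proved that the Lamb–Oseen vortex at circulation Reynolds number $\alpha$ relaxes rapidly to axisymmetry under perturbations of size $|\alpha|^{1/6}/\log|\alpha|$ in the Gaussian $L^2$ space. He left open whether this size is optimal. We prove rapid relaxation for perturbations of size $c|\alpha|^{1/2}$, at the optimal rate $|\alpha|^{1/3}$. We also show that it fails for some perturbations of size $O(|\alpha|^{1/2}\log^3|\alpha|)$. The threshold exponent is therefore $1/2$.

## 1. Introduction

In self-similar variables, the two-dimensional Navier–Stokes equations read

$$\partial_\tau w+v^w\cdot\nabla w=Lw,\qquad L=\Delta+\tfrac12\xi\cdot\nabla+1,\qquad \xi\in\mathbb R^2,\tag{1.1}$$

where $v^w=\frac{\xi^\perp}{2\pi|\xi|^2}*w$. The Lamb–Oseen vortices are the equilibria $\alpha G$, with $G=(4\pi)^{-1}e^{-|\xi|^2/4}$. The parameter $\alpha$ is the circulation divided by the viscosity.

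Let $X=L^2(G^{-1}d\xi)$, and let $X_1\subset X$ consist of the functions with zero mean and zero first moments. Equation (1.1) is globally well posed in $X$ and preserves $\alpha G+X_1$ [GW; Ga, Proposition 1.1 and Remarks 1.4]. We write $w_\circ$ for the angular average of $w$, and $w_{\ne}=w-w_\circ$.

### Previous results

Gallay and Wayne [GW] proved that every solution converges to an Oseen vortex, without an estimate of the time needed. Gallay and Rodrigues [GR] obtained uniform decay estimates for perturbations of a small size independent of $\alpha$.

After work of Maekawa [Ma] and Deng [De], Li, Wei and Zhang [LWZ] determined the pseudospectral bound of the linearized operator. On the nonradial part of $X_1$, the supremum of the resolvent norm over the imaginary axis is comparable to $|\alpha|^{-1/3}$.

To my knowledge, the best nonlinear result is the following.

**Theorem (Gallay [Ga, Theorem 1.3]).** *Let $|\alpha|$ be large, $w_0\in\alpha G+X_1$, and $M=\|w_0-\alpha G\|_X\le c|\alpha|^{1/6}/\log|\alpha|$. Then*

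$$\|w(\tau)-\alpha G\|_X\le CMe^{-\tau},\qquad \|w_{\ne}(\tau)\|_X\le CM\exp\Big(-\frac{c|\alpha|^{1/3}\tau}{\log|\alpha|}\Big).$$

Gallay remarks that it is not known whether the bound on $M$ is "optimal in any sense". At fixed circulation and viscosity $\nu\to0$, it corresponds to perturbations of size about $\nu^{5/6}$. An, He and Li [AHL] obtained $\nu^{2/3}$ for the Taylor–Couette flow and expected the thresholds of the two problems to be consistent.

### New results

**Theorem 1.** *There are absolute constants $\alpha_0,c,C>0$ with the following property. If $|\alpha|\ge\alpha_0$, $w_0\in\alpha G+X_1$, and*

$$M=\|w_0-\alpha G\|_X\le c|\alpha|^{1/2},$$

*then for all $\tau\ge0$,*

$$\|w(\tau)-\alpha G\|_X\le CMe^{-\tau},\tag{1.2}$$

$$\|w_{\ne}(\tau)\|_X\le CMe^{-c|\alpha|^{1/3}\tau}.\tag{1.3}$$

**Theorem 2.** *There are absolute constants $\alpha_0,c,C>0$ such that, for $|\alpha|\ge\alpha_0$ and $|\alpha|^{-1/6}\le R\le1$, some smooth $w_0\in\alpha G+X_1$ satisfies*

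$$\|w_0-\alpha G\|_X\le C|\alpha|R^3,\qquad \|(w_0)_{\ne}\|_X\le C|\alpha|^{-10},$$

$$\|w_{\ne}(\tau)\|_X\ge c|\alpha|^{-10}\quad\text{for }0\le\tau\le cR^2/\log|\alpha|.$$

*Consequently, for any choice of positive constants in (1.3), that estimate fails for large $|\alpha|$ for some data with $M=O(|\alpha|^{1/2}\log^3|\alpha|)$.*

Thus the admissible size improves from $\nu^{5/6}$ to $\nu^{1/2}$, and the exponent $1/2$ is sharp. The rate in (1.3) is also sharp, as one sees by letting $M\to0$ and using the lower resolvent bound of [LWZ].

Theorem 2 concerns the axisymmetrization estimate (1.3). I do not determine the threshold for (1.2) alone, and a logarithmic factor remains between the two theorems.

### Method

Gallay converts the resolvent bound into a semigroup bound and applies Duhamel's formula. This assigns to every radius the slowest relaxation rate, which is attained only at $|\xi|\approx|\alpha|^{1/6}$.

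We instead use the idea of Li, Zhang and Zhang [LZZ] for the exterior Taylor–Couette flow. They keep the *local* relaxation rate as a weight in the resolvent estimate and allow forcing in divergence form. They then pass to time by Plancherel's theorem, in place of the Gearhart–Prüss lemma. (See [CLWZ] for an earlier unweighted argument of this kind.)

In Sections 3 and 4 we do this for the nonlocal Oseen operator. We take the critical layer wider than the viscous one, so that the nonlinearity can be absorbed in the same way as the viscosity.

As shown in [LZZ], radius-dependent exponential time weights cannot be inserted in such estimates. We obtain exponential decay by a Campanato-type iteration: the distance to a suitable smooth radial solution is halved in each time interval of length $O(|\alpha|^{-1/3})$. This distance is measured by a Casimir functional in the spirit of Arnold [Ar]; see [GS] for the use of Arnold's ideas with viscosity.

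## 2. Notation

The constants in $\lesssim$ and $\approx$ are absolute. By the symmetry $w(\xi_1,\xi_2)\mapsto-w(\xi_1,-\xi_2)$, we assume $\alpha>0$. In polar coordinates $(r,\theta)$, set

$$\beta=\frac{\alpha}{8\pi},\qquad \ell=\beta^{-1/6},\qquad z=\frac{r^2}4,\qquad g=e^{-z/2},\qquad \sigma=\frac{1-e^{-z}}z .$$

Throughout, $\ell$ is sufficiently small.

Write $w=\beta(2g^2+gf)$, and let $\|\cdot\|_2$ be the norm of $L^2(\mathbb R^2)$. Then

$$\|w-\alpha G\|_X=\sqrt{4\pi}\,\beta\|f\|_2 .$$

Let $v=v^{gf}=(\partial_2\phi,-\partial_1\phi)$, where $-\Delta\phi=gf$. In particular, $\xi\cdot v=\partial_\theta\phi$. Equation (1.1) becomes

$$\partial_\tau f+Af+\beta\Lambda f=-\beta g^{-1}\operatorname{div}(gvf),\tag{2.1}$$

$$A=-\Delta+\frac{r^2}{16}-\frac12,\qquad \Lambda f=\partial_\theta(\sigma f-g\phi).$$

The space $X_1$ corresponds to $Y=\{g,\xi_1g,\xi_2g\}^\perp$. On $Y$, the harmonic oscillator satisfies $A\ge1$ and

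$$\langle Af,f\rangle=\|\nabla f+\tfrac14\xi f\|_2^2\approx\|f\|_V^2:=\|\nabla f\|_2^2+\|rf\|_2^2.\tag{2.2}$$

On each angular mode, $\Lambda$ is bounded and skew-adjoint. It annihilates $g$ and $\xi_ig$, so it preserves $Y$.

Solutions belong to $C([0,\infty);Y)\cap L^2_{\rm loc}([0,\infty);V)$, satisfy $\partial_\tau f\in L^2_{\rm loc}V^*$, and are smooth for $\tau>0$. This follows from standard parabolic theory and the bound $\|vf\|_2\lesssim\|f\|_2^{3/2}\|f\|_V^{1/2}$. It justifies the energy identities below.

For angular modes $f=\sum f_ke^{ik\theta}$ we use the variable $x=\log r$. **A prime denotes $\partial_x$, and $\|\cdot\|$ is the norm of $L^2(\mathbb R,dx)$.** Since $f$ is real, it suffices to treat $k\ge1$. Put

$$\|u\|_{V_k}^2=\|u'\|^2+\|(k+r^2)u\|^2,\qquad \|u\|_{H_k^1}^2=\|u'\|^2+k^2\|u\|^2.$$

Then $\|f_{\ne}\|_V^2\approx\sum_{k\ge1}\|f_k\|_{V_k}^2$, and

$$-\phi_k''+k^2\phi_k=r^2gf_k,\qquad \phi_k=\frac1{2k}e^{-k|\cdot|}*(r^2gf_k).\tag{2.3}$$

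The shear $s=-\sigma'=2(\sigma-g^2)$ satisfies

$$s\approx r^2(1+r)^{-4},\qquad (r^2s)'=r^4g^2,\qquad |s'|\lesssim s.\tag{2.4}$$

## 3. A weighted resolvent estimate

All integrals in this section are with respect to $dx$. Define

$$\eta=\eta_k=k^{-1/3}\big(\ell^{3/2}r^{-3/2}+\ell^{3/2}r^{-1/2}+\ell^2\big).\tag{3.1}$$

This will be the width of the critical layer in the variable $x$. The last term is the viscous far-field width used in [LZZ]. The first two are dictated by the nonlinearity.

The function $\eta$ is decreasing, and $|\eta'|\le\frac32\eta$. We also write

$$\eta^{3/2}=\kappa\,r^{-9/4}\rho^{3/2},\qquad \kappa=\kappa_k=k^{-1/2}\ell^{9/4},\qquad \rho=1+r+\ell^{1/2}r^{3/2}.$$

For a test function $\psi$, set

$$[\psi]=\sup_{|J|=2}\|\psi\|_{L^2(J)}^{1/2}\|\psi\|_{H^1(J)}^{1/2}+\|(k+r^2)^{1/2}\psi\|+\|\min(1,\eta)^{1/2}\psi'\|,$$

where $J$ ranges over intervals. Note that $\|\psi\|+\|\psi\|_\infty\lesssim[\psi]\lesssim\|\psi\|_{V_k}$.

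**Proposition 3.** *Let $k\ge1$, $c\in\mathbb R$ and $f\in V_k$, and define $\phi$ from $f$ by (2.3). If $k=1$, assume $\int r^3gf=0$. Suppose that $\|f\|_{V_k}\le D$ and that*

$$\Big|\int\big((\sigma-c)f-g\phi\big)\bar\chi\Big|\le D\|s\eta^3\chi\|_{V_k}\tag{3.2}$$

*for all compactly supported $\chi\in H^1$. Then, with $\Phi=\kappa^{-1}r^{1/4}\phi$,*

$$\|f/\eta\|+\|\Phi\|_{H_k^1}\lesssim D,\qquad \Big|\int\eta^{-3/2}f\bar\psi\Big|\lesssim D[\psi]\quad\text{for all }\psi.\tag{3.3}$$

By (2.3), $\Phi\in H^1$ a priori. In the proof, a *Gaussian factor* means a function $\mathsf g$ with $|\mathsf g|+|\mathsf g'|\lesssim g^{1/2}$. Every product $g\rho^i(s/r^2)^j$ with fixed real $i,j$ is a Gaussian factor.

### Step 1. A regularization of $1/(\sigma-c)$

Put $y=\sigma-c$. Let $x_c$ be the zero of $y$, with $x_c=+\infty$ if $c\le0$ and $x_c=-\infty$ if $c\ge1$. By (2.4),

$$|y|\gtrsim s\min(1,|x-x_c|).\tag{3.4}$$

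If $x_c$ is finite, then on $J=[x_c-1,x_c+1]$ we have

$$\frac sy=-\frac{a(x)}{x-x_c},\qquad \frac1{a(x)}=\int_0^1\frac{s(x_c+t(x-x_c))}{s(x)}\,dt .$$

Thus $a\approx1$ and $|a'|\lesssim1$.

Let $\mathcal A=\{k\eta\le1,\ r^2\eta\le1\}$, a compact and possibly empty set. Call $c$ *resonant* if $\operatorname{dist}(x_c,\mathcal A)\le2$. Put $\mathcal A_1=\mathcal A\cup J$ in the resonant case and $\mathcal A_1=\mathcal A$ otherwise. Let $\vartheta=(1-\operatorname{dist}(\cdot,\mathcal A_1))_+$. Then

$$(k+r^2)\eta\lesssim1\ \text{ on }\operatorname{supp}\vartheta,\qquad (k+r^2)\eta\ge1\ \text{ where }\vartheta\ne1.\tag{3.5}$$

Fix real even functions $\chi_0,\chi_1\in C_c^\infty(-1,1)$ such that

$$\chi_0=1\text{ near }0,\qquad \int\chi_0=0,\qquad \chi_1\ge0,\qquad \int\chi_1=1.$$

The constants $N\ge1$ and $\delta_0\le e^{-3}$ will be fixed in Step 2. In the resonant case, set

$$\delta=\delta_0\eta(x_c)\le e^3\delta_0,\qquad t=\frac{x-x_c}\delta,\qquad n=\chi_0(t)-Nt\chi_1(t).$$

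In the nonresonant case, set $n=0$ and omit every term involving $J$ below. In both cases define

$$m=(\vartheta-n)/y.$$

This function is real, Lipschitz and compactly supported. Outside $J$, (3.4) gives $|sm|+|(sm)'|\lesssim1$. On $J$,

$$sm=-\frac a\delta\big(P(t)+N\chi_1(t)\big),\qquad P(t)=\frac{1-\chi_0(t)}t.\tag{3.6}$$

Since $P$ is odd and $|P(t)|\lesssim1/|t|$, we have, uniformly in $\delta$,

$$\Big|\int_J\delta^{-1}P(t)\,\chi\Big|\lesssim\|\chi\|_{L^2(J)}^{1/2}\|\chi\|_{H^1(J)}^{1/2}.\tag{3.7}$$

Indeed, after subtracting $\chi(x_c)$, the region $|x-x_c|\le d$ contributes $O(d^{1/2}\|\chi'\|_{L^2(J)})$. The rest contributes $O(d^{-1/2}\|\chi\|_{L^2(J)})$. Take $d=\|\chi\|_{L^2(J)}/\|\chi\|_{H^1(J)}$.

### Step 2. Coercivity

Let $\mathcal V=r^2g^2m$. We claim that absolute constants $N,\delta_0,c_0>0$ can be chosen so that

$$\int\mathcal V|\Psi|^2\le(1-c_0)\|\Psi'\|^2+\tfrac72\|\Psi\|^2\qquad\text{for all }\Psi\in H^1.\tag{3.8}$$

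Put $U=r^2g^2/s$. The functions $U$ and $U'$ are bounded and tend to zero at $+\infty$. Also, $U$ has a positive lower bound on each half-line $(-\infty,x_1]$. Write

$$\mathcal V=\mathcal V_1-\mathcal V_2,\qquad \mathcal V_2=NUa\,\delta^{-1}\chi_1(t)\ge0,$$

with $\mathcal V_2=0$ in the nonresonant case. Outside $J$ we have $|\mathcal V_1|\lesssim U$. By (3.7),

$$\Big|\int_J\mathcal V_1\Psi_1\bar\Psi_2\Big|\lesssim\|U\|_{W^{1,\infty}(J)}\|\Psi_1\|_{H^1}\|\Psi_2\|_{H^1}.\tag{3.9}$$

These two bounds do not depend on $N$ or $\delta_0$.

*Case 1: $x_c\ge x_*$, where $x_*$ is a large absolute constant.* We have

$$\frac{r^2g^2}\sigma=\frac{4z^2}{e^z-1}\le\frac4{z^{-1}+\frac12+\frac z6}<3.1 .$$

Moreover, $c\le\sigma(x_*)$, and $\sigma(x_*)/\sigma(x_*/2)\to0$ as $x_*\to\infty$. Hence $\mathcal V_1\le3.2$ on $x\le x_*/2$ when $x_*$ is large. By the two bounds above, the region $x\ge x_*/2$ contributes $o(1)\|\Psi\|_{H^1}^2$ as $x_*\to\infty$. Fix $x_*$ so large that (3.8) holds in this case for all $c_0\le\frac12$.

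*Case 2: $x_c<x_*$ and $c$ is nonresonant.* For small $\ell$, we have $r^2\eta\le1$ on $x\le x_*$. Since $\eta$ decreases, a point of $\mathcal A$ to the left of $x_c$ would force $x_c\in\mathcal A$. So $\operatorname{supp}\vartheta$ lies to the right of $x_c$, and $\mathcal V\le0$.

*Case 3: $x_c<x_*$ and $c$ is resonant.* Let $\mathcal V_+=\mathbf 1_{x<x_c}\,r^2g^2/y$. By (2.4), the function $p=ry$ is a positive solution of $-p''+p=\mathcal V_+p$ on $(-\infty,x_c)$. For test functions on that half-line,

$$\int|\Psi_0'|^2+(1-\mathcal V_+)|\Psi_0|^2=\int p^2|(\Psi_0/p)'|^2\ge0.$$

By density, $\int\mathcal V_+|\Psi_0|^2\le\|\Psi_0\|_{H^1}^2$ whenever $\Psi_0\in H^1$ and $\Psi_0(x_c)=0$.

On the other hand, $\mathcal V_+\lesssim1+|x-x_c|^{-1}$ by (3.4). Hardy's inequality therefore gives

$$\int\mathcal V_+|\Psi_0|^2\le\tfrac12\|\Psi_0'\|^2+C\|\Psi_0\|^2.$$

A convex combination of the two bounds yields, for an absolute $c_0\in(0,\frac16]$,

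$$\int\mathcal V_+|\Psi_0|^2\le(1-3c_0)\|\Psi_0'\|^2+2\|\Psi_0\|^2.$$

Next,

$$\mathcal V_1\le\mathcal V_++C\frac{\mathbf 1_{|x-x_c|\le\delta}}{|x-x_c|},\qquad |\Psi_0(x)|^2\le|x-x_c|\,\|\Psi_0'\|^2.$$

So the same bound holds for $\mathcal V_1$, with an additional term $C\delta\|\Psi_0'\|^2$.

Apply it to $\Psi_0=\Psi-\Psi(x_c)(1-|x-x_c|)_+$, and use (3.9) for the remaining terms. This gives

$$\int\mathcal V_1|\Psi|^2\le(1-3c_0+C\delta)\|\Psi'\|^2+2\|\Psi\|^2+C|\Psi(x_c)|\,\|\Psi\|_{H^1}.$$

Since $Ua\gtrsim1$ on $J$, there is an absolute $c_1>0$ with

$$\int\mathcal V_2|\Psi|^2\ge c_1N\big(\tfrac12|\Psi(x_c)|^2-\delta\|\Psi'\|^2\big).$$

Choosing first $N$ large and then $\delta_0$ small proves (3.8).

### Step 3. Approximate inversion

Suppose that $\|u\|_{V_k}\le D$, $H\in L^2$, and

$$\Big|\int(yu-H)\bar\chi\Big|\le D\|s\eta^3\chi\|_{V_k}\tag{3.10}$$

for all compactly supported $\chi\in H^1$. Put $D_u=D+(D\|u/\eta\|)^{1/2}$, which is finite. We claim that

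$$\Big|\int\eta^{-3/2}(u-mH)\bar\psi\Big|\lesssim D_u[\psi].\tag{3.11}$$

Write $u-mH=m(yu-H)+(1-\vartheta)u+nu$.

For the first term, use (3.10) with $\chi=m\eta^{-3/2}\psi$. On $J$ we have $\eta\approx\delta$, and (3.6) gives

$$|sm|\lesssim(\delta+|x-x_c|)^{-1},\qquad |(sm)'|\lesssim(\delta+|x-x_c|)^{-2}.$$

Together with (3.5), these bounds show that

$$\|sm\,\eta^{3/2}\psi\|_{V_k}\lesssim\|sm\,\eta^{1/2}\psi\|+\|(sm)'\eta^{3/2}\psi\|+\|sm\,\eta^{3/2}\psi'\|\lesssim[\psi].$$

By (3.5), the second term contributes at most $\int(k+r^2)^{3/2}|u\psi|\le D[\psi]$.

For the third term, note that $\int n=0$. So $n$ has a primitive supported in $J$ with $L^2$ norm $O(\delta^{3/2})$. Integration by parts bounds its contribution by a constant times

$$\|u\|_{H^1}\|\psi\|_\infty+\|u\|_{L^\infty(J)}\|\psi'\|_{L^2(J)}.$$

Since $\|u\|_{L^\infty(J)}\lesssim(\delta D\|u/\eta\|)^{1/2}$, this proves (3.11).

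We shall also use the following implication:

$$\Big|\int\eta^{-3/2}u\bar\psi\Big|\lesssim D_u[\psi]\ \text{ for all }\psi\quad\Longrightarrow\quad \|u/\eta\|+D_u\lesssim D.\tag{3.12}$$

To prove it, take $\psi=\eta^{-1/2}u$. Each of the three terms of $[\psi]$ is $O(D_u)$. Hence $\|u/\eta\|^2\lesssim D^2+D\|u/\eta\|$.

### Step 4. The stream function for $k\ge2$

Apply (3.11) with $u=f$, $H=g\phi$ and $\psi=g\rho^{3/2}\Phi$. Then

$$[\psi]\lesssim\|\Phi\|_{H_k^1},\qquad \eta^{-3/2}\psi=\kappa^{-2}r^{5/2}g\phi .$$

By (2.3), the real part of the integral in (3.11) equals

$$\|\Phi'\|^2+(k^2-\tfrac1{16})\|\Phi\|^2-\int\mathcal V|\Phi|^2.$$

By (3.8), this is $\gtrsim\|\Phi\|_{H_k^1}^2$. Therefore

$$\|\Phi\|_{H_k^1}\lesssim D_f.\tag{3.13}$$

### Step 5. The stream function for $k=1$

We use the wave operator of [LWZ] and verify the properties we need. For $\lambda>0$, let

$$\mathcal K_\lambda^\pm\chi(x)=\int_0^\infty e^{-\lambda t}\chi(x\pm t)\,dt .$$

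If $\mathsf g$ is a Gaussian factor, then $\mathsf g\mathcal K_\lambda^\pm$ is bounded from $L^2$ to $V_1$. Define

$$S=\int_{-\infty}^xr^3gf,\qquad q=\frac S{r^2s},\qquad u=Tf=f-rgq=f-\frac{gr^2}s\mathcal K_3^-(gf).$$

Thus $T$ is bounded on $L^2$, and $\|u\|_{V_1}\lesssim D$. From (2.3), (2.4) and $S(+\infty)=0$, we get

$$\phi-\phi'=S/r=rsq,\qquad q'=\frac{rg}su,\qquad q(+\infty)=0.\tag{3.14}$$

Let $F=yf-g\phi\in L^2$. Differentiation gives $(yS-rs\phi)'=r^3gF$. Hence

$$TF=F-\frac g{rs}(yS-rs\phi)=yu.$$

For the adjoint of $T$ we have

$$s\eta^3(T^*\chi-\chi)=-g\rho^3\frac s{r^2}\,\mathcal K_{1/2}^+\Big(g\rho^{-3}\frac{r^4}{s^2}\,s\eta^3\chi\Big).$$

So $\|s\eta^3T^*\chi\|_{V_1}\lesssim\|s\eta^3\chi\|_{V_1}$. By truncation, (3.2) extends to the test function $T^*\chi$. Therefore $u$ satisfies (3.10) with $H=0$ and with $CD$ in place of $D$. By (3.11) and (3.12),

$$\Big|\int\eta^{-3/2}u\bar\psi\Big|\lesssim D[\psi].$$

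Now (3.14) gives $\frac54\Phi-\Phi'=\kappa^{-1}r^{5/4}sq$. For $\Xi\in C_c^\infty$, Fubini's theorem yields

$$\int(\tfrac54\Phi-\Phi')\bar\Xi=-\int\eta^{-3/2}u\bar\psi,\qquad \psi=g\rho^{3/2}\frac{r^2}s\,\mathcal K_{13/4}^-\Big(\frac s{r^2}\Xi\Big).$$

Here $[\psi]\lesssim\|\Xi\|$. Since $\|\frac54\Phi-\Phi'\|^2=\frac{25}{16}\|\Phi\|^2+\|\Phi'\|^2$, estimate (3.13) also holds for $k=1$.

### Step 6. Conclusion

We have $\eta^{-3/2}mg\phi=sm\,\mathsf g\Phi$, where $\mathsf g=g\rho^{-3/2}r^2/s$ is a Gaussian factor. Using $|sm|\lesssim1$ outside $J$, and (3.6)–(3.7) on $J$, we obtain

$$\Big|\int\eta^{-3/2}mg\phi\,\bar\psi\Big|\lesssim\|\Phi\|_{H^1}[\psi]\lesssim D_f[\psi].$$

Add this to (3.11) with $u=f$ and $H=g\phi$. Then (3.12) gives $\|f/\eta\|+D_f\lesssim D$, and (3.3) follows. ∎

## 4. Space-time estimates for the nonlinear equation

**Proposition 4.** *There is an absolute $\varepsilon_1>0$ with the following property. Let $f\in Y$ solve (2.1) on $I=[\tau_0,\tau_1]$, with $\sup_I\|f\|_2\le\varepsilon_1\ell^3$. Put*

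$$\mathcal D^2=\sup_I\|f_{\ne}\|_2^2+\int_I\|f_{\ne}\|_V^2\,d\tau.$$

*Then*

$$\int_I\|f_{\ne}\|_2^2\,d\tau\lesssim\ell^2\mathcal D^2,\tag{4.1}$$

$$\int_I\|f_{\ne}\,\partial_\theta\phi\|_2\,d\tau\lesssim\ell^3\mathcal D^2.\tag{4.2}$$

*Moreover, let $\mu(\tau,r)$ be real, vanish for $r\le1$, and satisfy*

$$\|(1+\ell r)\mu\|_2+\ell\|(1+\ell r)\partial_r\mu\|_2\le1\quad\text{on }I.$$

*Then*

$$\Big|\int_I\int_{\mathbb R^2}\frac\mu r\,f\,\partial_\theta\phi\,d\xi\,d\tau\Big|\lesssim\ell^4\mathcal D^2.\tag{4.3}$$

**Proof.** *Extension in time.* Extend $f_{\ne}$ to a continuous function $\tilde f$ on $\mathbb R$ by setting, mode by mode,

$$\tilde f(\tau)=\begin{cases}e^{-(\tau-\tau_1)(A+\beta\Lambda)}f_{\ne}(\tau_1),&\tau>\tau_1,\\ e^{-(\tau_0-\tau)(A-\beta\Lambda)}f_{\ne}(\tau_0),&\tau<\tau_0.\end{cases}$$

Then $\tilde f\in Y$. Skew-adjointness and (2.2) give $\int_{\mathbb R}\|\tilde f\|_V^2\lesssim\mathcal D^2$. Set

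$$f^\sharp=\operatorname{sign}(\tau-\tau_0)\tilde f,\qquad Q=\mathbf 1_I\,(v_\circ f_{\ne}+v_{\ne}f),$$

where $v_\circ$ and $v_{\ne}$ are the velocities of $gf_\circ$ and $gf_{\ne}$. On the whole time axis,

$$(\partial_\tau+\beta\Lambda)\tilde f=-Af^\sharp-\beta\big(g^{-1}\operatorname{div}(gQ)\big)_{\ne}.\tag{4.4}$$

*Plancherel.* Let $\omega=r^2s\eta_1^3$. By (2.4) and (3.1), we have $|\omega'|\lesssim\omega$ and

$$\omega\gtrsim\ell^6,\qquad \omega\gtrsim\frac{\ell^{9/2}}{r^{1/2}(1+r)},\qquad \frac\omega{r\eta_1}\gtrsim\frac{\ell^3}{(1+r)^2}.\tag{4.5}$$

Take the Fourier transform of (4.4) in time, with frequency $\lambda$. Write $\hat f_k$ for the transform of $\tilde f_k$, and $\hat Q_k$ for that of the $k$th mode of the polar components of $Q$. Test with $r^{-2}\chi e^{ik\theta}$ and divide by $k\beta$. With $c=-\lambda/(k\beta)$, this gives

$$\Big|\int\big((\sigma-c)\hat f_k-g\hat\phi_k\big)\bar\chi\,dx\Big|\lesssim\frac{\ell^6}k\|\hat f_k^\sharp\|_{V_k}\|r^{-2}\chi\|_{V_k}+\frac1k\|r\hat Q_k/\omega\|\,\|\omega r^{-2}\chi\|_{V_k}.$$

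We have $\omega r^{-2}/k=s\eta_k^3$ and $\ell^6\|r^{-2}\chi\|_{V_k}\lesssim\|\omega r^{-2}\chi\|_{V_k}$. So, for almost every $\lambda$, Proposition 3 applies with

$$D=D_k(\lambda)=C\big(\|\hat f_k\|_{V_k}+\|\hat f_k^\sharp\|_{V_k}+\|r\hat Q_k/\omega\|\big).$$

Put $Z(\tau)^2=\sum_{k\ge1}\|f_k/\eta_k\|^2$. This is integrable on $I$, since $Z\lesssim\ell^{-2}\|f_{\ne}\|_V$. Plancherel's theorem gives

$$\int_IZ^2\lesssim\sum_k\int D_k^2\,d\lambda\lesssim\mathcal D^2+\int_I\|Q/\omega\|_2^2.\tag{4.6}$$

*Absorbing the nonlinearity.* We have $r^2g\eta_k\lesssim k^{-1/3}\ell^{3/2}e^{-|x|/2}$. By (2.3) and Cauchy–Schwarz,

$$|\phi_k'|+k|\phi_k|\lesssim k^{-5/6}\ell^{3/2}e^{-|x|/2}\|f_k/\eta_k\|.$$

Since $(k^{-5/6})$ is square summable,

$$|\partial_\theta\phi|\le r|v_{\ne}|\lesssim\ell^{3/2}e^{-|x|/2}Z.\tag{4.7}$$

Also,

$$|v_\circ|=\frac1r\Big|\int_0^rgf_\circ\,\varrho\,d\varrho\Big|\lesssim(1+r)^{-2}\|f\|_2,$$

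where for $r\ge1$ we use that $gf_\circ$ has mean zero.

Combine these bounds with (4.5) and $\|f_{\ne}/(r\eta_1)\|_2\lesssim Z$. The result is

$$\|Q/\omega\|_2\lesssim\ell^{-3}\|f\|_2\,Z\le\varepsilon_1Z.$$

For small $\varepsilon_1$, (4.6) now yields

$$\int_IZ^2+\sum_k\int D_k^2\,d\lambda\lesssim\mathcal D^2.\tag{4.8}$$

*Proof of (4.1) and (4.2).* For $r\le1/\ell$ we have $r\eta_1\le3\ell^{3/2}e^{|x|/2}$. For $r\ge1/\ell$ we have $\ell^{-3/2}e^{-|x|/2}\le r$. Hence

$$\|\ell^{-3/2}e^{-|x|/2}f_{\ne}\|_2\lesssim Z+\|f_{\ne}\|_V.\tag{4.9}$$

Estimates (4.7)–(4.9) give (4.2).

The weight in (4.9) is at least $1/\ell$ on $\ell\le r\le1/\ell$. On the complement, use $\|(r^{-1}+r)f_{\ne}\|_2\lesssim\|f_{\ne}\|_V$. This gives (4.1).

*Proof of (4.3).* Let $\mathcal H_k$ be the Hilbert space of functions vanishing for $x\le0$, with norm

$$|\psi|_k^2=\ell^{-1}\|\psi\|^2+\ell\|\psi'\|^2+\|(k+r^2)^{1/2}\psi\|^2.$$

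Since $\eta_k\le3\ell$ for $x\ge0$, we have $[\psi]\lesssim|\psi|_k$. By (3.3), (4.8) and Plancherel's theorem in Hilbert spaces,

$$\sum_k\int_I\Big(\|\eta_k^{-3/2}f_k\|_{\mathcal H_k^*}^2+\|\Phi_k\|_{H_k^1}^2\Big)d\tau\lesssim\mathcal D^2,\qquad \Phi_k=\kappa_k^{-1}r^{1/4}\phi_k.\tag{4.10}$$

Let $\Theta=(\rho/r)^{3/2}\mu$. For $r\ge1$ we have $(\rho/r)^{3/2}\lesssim1+\ell r$. The assumption on $\mu$ therefore gives

$$\|r\Theta\|\lesssim1,\qquad \|\Theta'\|\lesssim\ell^{-1},\qquad \|\Theta\|_\infty\lesssim\ell^{-1/2}.$$

Consequently, $|\Theta\Phi_k|_k\lesssim\ell^{-1/2}\|\Phi_k\|_{H_k^1}$. The contribution of mode $k$ to the spatial integral in (4.3) is bounded by a constant times

$$k\Big|\int r\mu f_k\bar\phi_k\,dx\Big|=k\kappa_k^2\Big|\int\eta_k^{-3/2}f_k\,\overline{\Theta\Phi_k}\,dx\Big|.$$

Since $k\kappa_k^2=\ell^{9/2}$, estimate (4.3) follows from (4.10). ∎

## 5. Energy relative to a smooth radial solution

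**Proposition 5.** *There is an absolute $C_1\ge1$ with the following property. Let $K\ge1$, and let $\varepsilon$ and $\ell$ be sufficiently small in terms of $K$. Let $f\in Y$ solve (2.1) on $I=[\tau_0,\tau_1]$, where $|I|\le K\ell^2$. Set*

$$b(\tau)=e^{-(\tau-\tau_0+\ell^2)A}b_*,\qquad u=f-b,$$

*where $b_*\in Y$ is radial. If $\|b_*\|_2\le\varepsilon\ell^3$ and $\sup_I\|u\|_2\le\varepsilon\ell^3$, then*

$$\sup_I\|u\|_2^2+\int_I\big(\langle Au,u\rangle+\ell^{-2}\|u_{\ne}\|_2^2\big)d\tau\le C_1^2\|u(\tau_0)\|_2^2.\tag{5.1}$$

**Proof.** *The reference solution.* Put $B=gb$, $W=2g^2+B$ and $h=gu$. Then $\partial_\tau W=LW$ and

$$\partial_\tau h+\beta(v^W+v^h)\cdot\nabla h+\beta v^h\cdot\nabla W=Lh.\tag{5.2}$$

Moreover, $v^W\cdot\nabla z=0$ and $v^h\cdot\nabla z=\frac12\partial_\theta\phi$.

The standard elliptic estimates for the harmonic oscillator give, for fixed $i$ and $j$,

$$\|r^i\nabla^jb\|_2\lesssim\|A^{(i+j)/2}b\|_2\lesssim\varepsilon\ell^{3-i-j}.\tag{5.3}$$

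By Agmon's inequality, $\|\nabla^jB\|_\infty\lesssim\varepsilon\ell^{2-j}$ and $\|\nabla^2\partial_\tau B\|_\infty\lesssim\varepsilon\ell^{-2}$.

Let $\gamma=-\partial_zW=2g^2-2B_r/r$. We have $B_r/r=\int_0^1B_{rr}(tr)\,dt$. Hence, on $r\le2$, that is on $0\le z\le1$,

$$\tfrac12\le\gamma\le3,\qquad |\partial_r\gamma|\lesssim1+\varepsilon/\ell,\qquad |\partial_\tau\gamma|\lesssim\varepsilon\ell^{-2}.\tag{5.4}$$

*The functional.* Let $\tilde\gamma$ be the continuous extension of $\gamma|_{0\le z\le1}$ to $z\in\mathbb R$ that is constant on each side of $[0,1]$. For $z\in[0,1]$ and $h\in\mathbb R$, define $d=d(\tau,z,h)$ and $e^{\rm in}$ by

$$\int_{z-d}^z\tilde\gamma=h,\qquad e^{\rm in}(\tau,z,h)=\int_0^hd(\tau,z,h_1)\,dh_1.$$

Implicit differentiation gives

$$d_h=\frac1{\tilde\gamma(z-d)}\approx1,\qquad d_z=1-\gamma d_h,\qquad |d_\tau|\lesssim\varepsilon\ell^{-2}|h|.$$

Integrating in $h$, we obtain

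$$e^{\rm in}\approx h^2,\qquad e^{\rm in}_z+\gamma e^{\rm in}_h=h,\qquad |e^{\rm in}_\tau|\lesssim\varepsilon\ell^{-2}h^2.\tag{5.5}$$

Define $r_1\in[0,2]$ by letting $r_1^2/4$ be the point of $[0,1]$ nearest to $z-d$. Then $r|r-r_1|\le|r^2-r_1^2|\le4|d|$. So (5.4) gives

$$r|d_z|\lesssim r\,|\tilde\gamma(z-d)-\gamma(z)|\lesssim(1+\varepsilon/\ell)|h|.\tag{5.6}$$

Outside the core we use $e^{\rm out}=h^2/(4g^2)=u^2/4$. Fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Set

$$e=\chi e^{\rm in}+(1-\chi)e^{\rm out},\qquad \mathcal E=\int e(\tau,z,h)\,d\xi\approx\|u\|_2^2.$$

By (5.5) and direct computation,

$$e_z+\gamma e_h=h+\mathcal R-\frac\mu r\,u,\tag{5.7}$$

where

$$\mathcal R=\chi_z(e^{\rm in}-e^{\rm out})+\tfrac14(1-\chi)u^2,\qquad \mu=(1-\chi)B_r/g.$$

As a function of $(\tau,r,u)$, the term $\mathcal R$ satisfies $|\partial_u\mathcal R|\lesssim|u|$.

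*The energy identity.* Since the velocities are divergence free, (5.2) gives

$$\frac{d\mathcal E}{d\tau}=\int e_\tau+\int e_h\,Lh+\frac\beta2\int(e_z+\gamma e_h)\,\partial_\theta\phi.\tag{5.8}$$

Write $Lh=\operatorname{div}j$, where $j=\nabla h+\frac12\xi h=g(\nabla u+\frac14\xi u)$. The full spatial gradient of $e_h^{\rm out}$ is $j/(2g^2)$. With (5.6), it follows that

$$\nabla\big(e_h(\tau,z,h)\big)=e_{hh}\,j+O\big((1+\varepsilon/\ell)|h|\mathbf 1_{r\le2}\big),\qquad e_{hh}\approx g^{-2}.$$

By (2.2), (5.5) and Young's inequality, there is an absolute $c_2>0$ with

$$\int e_\tau+\int e_h\,Lh\le-c_2\|u\|_V^2+C(1+\varepsilon\ell^{-2})\|u\|_2^2.\tag{5.9}$$

*The transport terms.* Put $\mathcal U^2=\sup_I\|u\|_2^2+\int_I\|u\|_V^2$. If $2\varepsilon\le\varepsilon_1$, Proposition 4 applies to $f$. Since $u_{\ne}=f_{\ne}$, we have $\mathcal D\le\mathcal U$. We treat the three terms of (5.7) in turn.

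First, $\int h\,\partial_\theta\phi=0$, because $\partial_\theta(-\Delta)^{-1}$ is skew-symmetric on nonradial functions.

Second, $\partial_\theta\phi$ has zero angular mean, so we may subtract $\mathcal R(\tau,r,u_\circ)$ from $\mathcal R$. By (4.2),

$$\beta\int_I\Big|\int\mathcal R\,\partial_\theta\phi\Big|\lesssim\ell^{-6}\int_I\int|\partial_\theta\phi|\,|f_{\ne}|\,(|u|+|u_\circ|)\lesssim\ell^{-6}\cdot\ell^3\mathcal U^2\cdot\varepsilon\ell^3=\varepsilon\mathcal U^2.$$

Third, $\mu=(1-\chi)(b_r-rb/4)$, so (5.3) gives

$$\|(1+\ell r)\mu\|_2+\ell\|(1+\ell r)\partial_r\mu\|_2\lesssim\varepsilon\ell^2.$$

In this term we may replace $u$ by $f$, because their difference is radial. By (4.3), its contribution over any initial subinterval of $I$ is $O(\ell^{-6}\cdot\varepsilon\ell^2\cdot\ell^4\mathcal U^2)=O(\varepsilon\mathcal U^2)$.

Integrating (5.8), we conclude that

$$\mathcal U^2\le C\|u(\tau_0)\|_2^2+CK(\ell^2+\varepsilon)\,\mathcal U^2,$$

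with $C$ absolute. For small $\ell$ and $\varepsilon$, the last term is absorbed. Estimate (4.1) then gives (5.1). ∎

## 6. Proof of Theorem 1

Fix $K=8C_1^2$. Then fix $\varepsilon$ and an upper bound for $\ell$ as in Proposition 5, with $K\ell^2\le\frac12$. Let $m_0=\|f(0)\|_2$. If the constant $c$ in Theorem 1 is small, then $2C_1m_0\le\varepsilon\ell^3$.

We construct times $\tau_j$ and decompositions $f=b_j+u_j$, valid for $\tau\ge\tau_j$, such that

$$\|u_j(\tau_j)\|_2\le2^{-j}m_0,\qquad b_j(\tau)=\sum_{i=1}^je^{-(\tau-\tau_i+\ell^2)A}a_i.\tag{6.1}$$

Here the $a_i\in Y$ are radial and satisfy $\|a_i\|_2\le C_12^{1-i}m_0$. Start with $\tau_0=0$ and $b_0=0$.

Suppose that step $j$ has been constructed. Since $\sum\|a_i\|_2\le\varepsilon\ell^3$, the function $b_j$ has the form required in Proposition 5. As long as $\|u_j\|_2\le\varepsilon\ell^3$, estimate (5.1) improves this bound to $\varepsilon\ell^3/2$. By continuity, (5.1) holds on all of $[\tau_j,\tau_j+K\ell^2]$.

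Averaging over the second half of this interval, we find $\tau_{j+1}\in[\tau_j+\frac12K\ell^2,\tau_j+K\ell^2]$ at which

$$\|(u_j)_{\ne}\|_2^2+\ell^2\langle Au_j,u_j\rangle\le\frac{2C_1^2}K\|u_j(\tau_j)\|_2^2=\tfrac14\|u_j(\tau_j)\|_2^2.$$

Set $a_{j+1}=(u_j)_\circ(\tau_{j+1})$. By (5.1), $\|a_{j+1}\|_2\le C_12^{-j}m_0$. At time $\tau_{j+1}$,

$$u_{j+1}=(u_j)_{\ne}+(1-e^{-\ell^2A})a_{j+1}.$$

The two terms are orthogonal, and $(1-e^{-t})^2\le t$ for $t\ge0$. Hence $\|u_{j+1}(\tau_{j+1})\|_2\le\frac12\|u_j(\tau_j)\|_2$. This completes the induction, and $\tau_j\to\infty$.

For $\tau\in[\tau_j,\tau_{j+1}]$ we have $\tau\le(j+1)K\ell^2$. Therefore

$$\|f_{\ne}(\tau)\|_2\le\|u_j(\tau)\|_2\le C_12^{-j}m_0\le2C_1m_0\,2^{-\tau/(K\ell^2)}.$$

Since $\ell^{-2}=\beta^{1/3}$, this is (1.3). It also gives $\|u_j(\tau)\|_2\lesssim m_0e^{-\tau}$.

Finally, $A\ge1$ on $Y$ and $\tau_i\le i/2$. Thus

$$\|b_j(\tau)\|_2\le2C_1m_0\,e^{-\tau}\sum_{i\ge1}(\sqrt e/2)^i\lesssim m_0e^{-\tau}.$$

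This proves (1.2). ∎

## 7. Proof of Theorem 2

We flatten the vorticity in the disk $r\le2R$, so that the core rotates almost rigidly. A small nonradial disturbance placed there is not sheared. Set

$$\gamma_0=\beta^{-4},\qquad T=\frac{R^2}{64\log\beta}.$$

### The radial solution

Fix a smooth nondecreasing function $\vartheta$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let

$$p_0(z)=\gamma_0+\lambda\,\vartheta(z/R^2),$$

where $\lambda$ is determined by $\int_0^\infty ze^{-z}p_0\,dz=1$. Then $0<\lambda\le3$ and $\gamma_0+\lambda=1+O(R^4)$.

Let $p$ be the bounded smooth solution of

$$p_\tau=zp_{zz}+(2-z)p_z,\qquad p(0)=p_0.$$

This is the radial Ornstein–Uhlenbeck equation in $\mathbb R^4$, and $e^\tau p_z$ solves the corresponding equation in $\mathbb R^6$. The maximum principle gives

$$\gamma_0\le p\le4,\qquad 0\le p_z\lesssim R^{-2}.\tag{7.1}$$

Define $\gamma=2e^{-z}p$ and $W=\int_z^\infty\gamma$. On radial functions, $L=z\partial_z^2+(1+z)\partial_z+1$. Direct computation gives

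$$W_\tau=LW,\qquad \gamma_\tau=L\gamma+\gamma\,p_z/p,\qquad \int W\,d\xi=8\pi.$$

Also,

$$|W(0)-2g^2|\lesssim R^4g^2+R^2\mathbf 1_{z\le2R^2}.$$

So $W(0)-2g^2$ belongs to $X_1$ and has norm $O(R^3)$.

### The perturbation

For $\mathsf x\in\mathbb R^2$ and $0\le t\le T$, let

$$\zeta(\mathsf x,t)=\frac{T^2(\mathsf x_1-i\mathsf x_2)^2}{(2T-t)^3}\exp\Big(-\frac{|\mathsf x|^2}{4(2T-t)}\Big).$$

This function satisfies $\zeta_t+\Delta\zeta=0$, $\partial_\theta\zeta=-2i\zeta$, and

$$|\zeta|\lesssim e^{-|\mathsf x|^2/(16T)},\qquad |\nabla\zeta|\lesssim T^{-1/2},\qquad \|\zeta\|_2\approx T^{1/2}.$$

Take

$$h_0=\beta^{-11}T^{-1/2}\operatorname{Re}\zeta(\cdot,0),\qquad w_0=\beta\big(W(0)+h_0\big).$$

The function $h_0$ has only the angular modes $\pm2$, and $\|h_0\|_X\approx\beta^{-11}$. Hence $w_0\in\alpha G+X_1$ satisfies the two upper bounds of Theorem 2.

Write the solution as $w=\beta(W+h)$. Then $h$ solves (5.2).

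### The perturbation remains small

Let $E=\int h^2/\gamma$. By (7.1), $\|h\|_X^2\lesssim E$ and $E(0)\lesssim\beta^{-18}$. Integration by parts gives

$$2\int\frac h\gamma Lh-\int\frac{h^2}{\gamma^2}L\gamma=-2\int\gamma\,|\nabla(h/\gamma)|^2.$$

Apply (5.8) with $e=h^2/\gamma$, and use $\int h\,\xi\cdot v^h=0$. We obtain

$$\frac{dE}{d\tau}=-2\int\gamma\,|\nabla(h/\gamma)|^2-\int\frac{h^2}\gamma\frac{p_z}p+\frac\beta2\int(\xi\cdot v^h)\frac{h^2}\gamma\Big(1-\frac{p_z}p\Big).$$

The first two terms are nonpositive. Hence

$$\frac{dE}{d\tau}\le C\beta^5R^{-2}\|\xi\cdot v^h\|_\infty E.$$

For $\tau\le1$, the maximum principle for $W$ and for $W+h$ gives $\|h\|_\infty\lesssim1$. The identity $\xi\cdot(\xi-\tilde\xi)^\perp=\tilde\xi\cdot(\xi-\tilde\xi)^\perp$ in the Biot–Savart integral then shows that

$$\|\xi\cdot v^h\|_\infty\lesssim\|rh\|_{L^1}+\|rh\|_{L^3}\lesssim E^{1/2}+E^{1/3}.$$

As long as $E\le2E(0)$, we therefore have $dE/d\tau\le C\beta^{-1}R^{-2}E$. For large $\beta$, continuity gives

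$$\|h(\tau)\|_X\lesssim\beta^{-9}\qquad(0\le\tau\le R^2).\tag{7.2}$$

### The perturbation does not decay

Return to physical variables by setting

$$\mathsf h(\mathsf x,t)=(1+t)^{-1}h\big(\mathsf x/\sqrt{1+t},\ \log(1+t)\big),$$

and define $\mathsf W$ from $W$ in the same way. Then $\mathsf W=e^{t\Delta}W(0)$. Let $\Omega(r,t)$ be the angular velocity of $\mathsf W$, and let $\mathsf v=v^{\mathsf h}$. The equation for $\mathsf h$ is

$$\mathsf h_t+\beta\big(\Omega\,\partial_\theta\mathsf h+\mathsf v\cdot\nabla\mathsf W+\mathsf v\cdot\nabla\mathsf h\big)=\Delta\mathsf h.$$

Initially, $|\nabla\mathsf W|\lesssim\gamma_0+\mathbf 1_{r\ge2R}$. For $r\le R$ and $t\le T$, the heat kernel gives

$$|\nabla\mathsf W|\lesssim\gamma_0+e^{-R^2/(4T)}\lesssim\gamma_0.$$

Hence $|\Omega(r,t)-\Omega(0,t)|\lesssim\gamma_0$ in the same region. For $r\ge R$ we have $|\zeta|\lesssim\gamma_0$. Since $\|\Omega\|_\infty+\|\nabla\mathsf W\|_{L^{4/3}}\lesssim1$, it follows that

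$$\|(\Omega-\Omega(0,t))\zeta\|_\infty+\|\zeta\nabla\mathsf W\|_{L^{4/3}}\lesssim\beta^{-4}.\tag{7.3}$$

Let $\mathcal I(t)=\int\mathsf h\zeta\,d\mathsf x$. Then $|\mathcal I(0)|\approx\beta^{-11}T^{1/2}$, and

$$\frac{d\mathcal I}{dt}=-2i\beta\int\Omega\,\mathsf h\zeta-\beta\int\zeta\,\mathsf v\cdot\nabla\mathsf W+\beta\int\mathsf h\,\mathsf v\cdot\nabla\zeta.$$

By (7.2) and the Hardy–Littlewood–Sobolev inequality,

$$\|\mathsf h\|_{L^1}+\|\mathsf h\|_{L^{4/3}}+\|\mathsf v\|_{L^4}\lesssim\beta^{-9}.$$

Together with (7.3), this gives

$$\Big|\frac{d\mathcal I}{dt}+2i\beta\,\Omega(0,t)\,\mathcal I\Big|\lesssim\beta^{-12}+\beta^{-17}T^{-1/2}.$$

Since $\Omega(0,t)$ is real, $|\mathcal I|$ changes by $O(\beta^{-12}T^{1/2})$ on $[0,T]$. For large $\beta$, we conclude that $|\mathcal I(t)|\ge\frac12|\mathcal I(0)|$ on this interval.

The function $\zeta$ has zero angular mean, so

$$\|\mathsf h_{\ne}(t)\|_2\ge\frac{|\mathcal I(t)|}{\|\zeta(t)\|_2}\gtrsim\beta^{-11}.$$

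Therefore $\|w_{\ne}(\tau)\|_X\gtrsim\beta^{-10}$ for $0\le\tau\le\log(1+T)$. This is the asserted lower bound.

For the last assertion, take $R^2=K\alpha^{-1/3}\log^2\alpha$ with $K\ge1$ fixed. Then $M\lesssim K^{3/2}\alpha^{1/2}\log^3\alpha$. At $\tau=cR^2/\log\alpha$, an estimate of the form (1.3) with constants $C'$ and $c'$ would give

$$c\,\alpha^{-10}\le C'M\alpha^{-cc'K}.$$

If $cc'K\ge11$, this is false for large $\alpha$. ∎

Taking $R^2=K\alpha^{-1/3}\log^3\alpha$ shows in the same way that Gallay's slower rate $|\alpha|^{1/3}/\log|\alpha|$ fails for some data with $M=O(|\alpha|^{1/2}\log^{9/2}|\alpha|)$. So $1/2$ is also the sharp exponent for his original statement.

## References

- [AHL] X. An, T. He, T. Li, *Enhanced dissipation and nonlinear asymptotic stability of the Taylor–Couette flow for the 2D Navier–Stokes equations*, arXiv:2112.15357.
- [Ar] V. I. Arnold, *On an a priori estimate in the theory of hydrodynamical stability*, Izv. Vyssh. Uchebn. Zaved. Mat. (1966), no. 5.
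- [CLWZ] Q. Chen, T. Li, D. Wei, Z. Zhang, *Transition threshold for the 2-D Couette flow in a finite channel*, Arch. Ration. Mech. Anal. 238 (2020).
- [De] W. Deng, *Pseudospectrum for Oseen vortices operators*, arXiv:1109.4798.
- [Ga] Th. Gallay, *Enhanced dissipation and axisymmetrization of two-dimensional viscous vortices*, Arch. Ration. Mech. Anal. 230 (2018); arXiv:1707.05525.
- [GR] Th. Gallay, L. M. Rodrigues, *Sur le temps de vie de la turbulence bidimensionnelle*, Ann. Fac. Sci. Toulouse Math. 17 (2008).
- [GS] Th. Gallay, V. Šverák, *Arnold's variational principle and its application to the stability of planar vortices*, arXiv:2110.13739.
- [GW] Th. Gallay, C. E. Wayne, *Global stability of vortex solutions of the two-dimensional Navier–Stokes equation*, Comm. Math. Phys. 255 (2005).
- [LWZ] T. Li, D. Wei, Z. Zhang, *Pseudospectral and spectral bounds for the Oseen vortices operator*, arXiv:1701.06269.
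- [LZZ] T. Li, P. Zhang, Y. Zhang, *Linear enhanced dissipation for the 2D Taylor–Couette flow in the exterior region: A supplementary example for Gearhart–Prüss type lemma*, arXiv:2501.14187.
- [Ma] Y. Maekawa, *Spectral properties of the linearization at the Burgers vortex in the high rotation limit*, J. Math. Fluid Mech. 13 (2011).
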